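\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title{Sharp $L^p$-estimates of the Schr\"odinger maximal function in $\mathbb{R}^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the sharp exponent in the $L^p$ estimate for the Schr\"odinger maximal function, in every dimension and for every $p\geq2$. It equals the lower bound of Du, Kim, Wang and Zhang. We also obtain the global scale-invariant maximal estimate in the optimal range of $p$, apart from the endpoint. In $\mathbb R^3$ this range is $p>30/11$. The proof combines polynomial partitioning with decoupling.
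\end{abstract}

\maketitle

\section{Introduction}

Consider the free Schr\"odinger equation $iu_t-\Delta u=0$ on $\ZR^n\times\ZR$ with initial datum $f$, and write its solution as
\[
e^{it\Delta}f(x)=(2\pi)^{-n}\int e^{i(x\cdot\xi+t|\xi|^2)}\widehat f(\xi)\,d\xi .
\]
With $m$ running over the integers, set
\begin{align*}
\gamma_{n,p}&=\max\Big\{0,\ \max_{1\le m\le n}\Big[\frac{m}{2(m+1)}-\frac{n+m}{2}\Big(\frac12-\frac1p\Big)\Big]\Big\},\\
p_n&=\max_{1\le m\le n}\Big(2+\frac{4}{n-1+m+n/m}\Big).
\end{align*}
Then $\gamma_{n,p}=0$ exactly when $p\ge p_n$. Our main result is the following.

\begin{theorem}\label{main}
Let $n\ge1$, $2\le p<\infty$ and $\epsilon>0$. For all $R\geq1$ and all $f$ with ${\rm supp}\,\widehat f\subset B(0,1)$,
\begin{equation}\label{max}
\Big\|\sup_{0<t\le R}|e^{it\Delta}f|\Big\|_{L^p(B(0,R))}\le C_{n,p,\epsilon}\,R^{\gamma_{n,p}+\epsilon}\|f\|_2 .
\end{equation}
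\end{theorem}

\begin{remark}
For no $n$ and $p$ can $\gamma_{n,p}$ be replaced by a smaller number. For $n\ge3$ this is \cite[Theorem 1.1]{DKWZ}. For $n\le2$ it follows from the examples in \cite{DK,B}.
\end{remark}

Estimates of this type come from Carleson's question \cite{C} on the almost everywhere convergence of $e^{it\Delta}f$ to $f$. The case $n=1$ is due to Kenig, Ponce and Vega \cite{KPV}. For $n=2$, Du and X.~Li \cite{DL} obtained the exponent $\frac2p-\frac58$ for $2\le p\le3.2$, and conjectured the exponent $0$ for $p\geq3$. Du, Guth and Li \cite{DGL} proved that conjecture, which gives \eqref{max} for $n=2$. Du and Zhang \cite{DZ} proved \eqref{max} for $p=2$ in all dimensions. Convergence at the endpoint regularity $H^{n/(2(n+1))}$ is the subject of the recent preprints \cite{OA}.

For $n\ge3$ and $p>2$ the pattern of the planar case breaks down. This was discovered by Du, Kim, Wang and Zhang \cite{DKWZ}, who posed the problem of finding the sharp exponent. Ranges of $p$ in which the exponent is $0$ were obtained by Wu \cite{Wu}, by Cao, Miao and Wang \cite{CMW}, and by Du and J.~Li \cite{DJL}. The last of these is the best earlier result known to us:
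\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccc}
 & n=3 & n=4 & n=5\\ \hline
\text{threshold in \cite{DJL}} & 2+\frac{26}{35} & 2+\frac{146}{245} & 2+\frac{730}{1459}\\
\text{sharp threshold } p_n & 2+\frac{8}{11} & 2+\frac47 & 2+\frac8{17}
\end{array}
\]
For large $n$ the earlier thresholds are $2+\frac4n+O(n^{-2}\log n)$, whereas $p_n=2+\frac4n-8n^{-3/2}+O(n^{-2})$. Theorem \ref{main} solves the problem of \cite{DKWZ}. Its new cases have $n\ge3$ and $p>2$. It also contains the maximal estimates of \cite{DL,DGL,DZ}, which are not used in the proof.

Above $p_n$ we can remove the factor $R^\epsilon$ and all localizations.

\begin{theorem}\label{global}
For $p_n<p<\infty$,
\[
\Big\|\sup_{t\in\ZR}|e^{it\Delta}f|\Big\|_{L^p(\ZR^n)}\le C_{n,p}\|f\|_{\dot H^{\frac n2-\frac np}(\ZR^n)} .
\]
\end{theorem}

By the remark above, this fails for $2\le p<p_n$. We do not decide the endpoint $p=p_n$, nor whether $R^\epsilon$ is needed in \eqref{max} when $p\le p_n$.

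In Section \ref{sec-red} both theorems are reduced to a weighted $L^2$ estimate.

\begin{theorem}\label{weighted}
Let $X$ be a set of lattice unit cubes in $[-R,R]^{n+1}$ such that every ball of radius $r\ge1$ meets at most $C_0r^n$ of them. For $2\le p<\infty$, $\epsilon>0$ and ${\rm supp}\,\widehat f\subset B(0,1)$,
\begin{equation}\label{wt}
\sum_{Q\in X}\sup_{(x,t)\in Q}|e^{it\Delta}f(x)|^2\le C_{n,p,\epsilon,C_0}\,R^\epsilon\,(\#X)^{1-\frac2p}R^{2\gamma_{n,p}}\|f\|_2^2 .
\end{equation}
\end{theorem}

To prove it we pass from wave packets of length $R$ to unit cubes through many intermediate scales. Each passage admits two bounds. One comes from orthogonality, and is good when a packet meets $X$ at few times or in few transverse positions. The other comes from decoupling, and is good when the frequencies lie near a plane of low dimension. If both bounds are poor, polynomial partitioning shows that $X$ is large. We partition the incidences between $X$ and the packets rather than the function. This lets us run the partitioning once for every width of tube and combine the resulting inequalities.

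Several ingredients are borrowed. The descent through varieties and the idea of transverse equidistribution are due to Guth \cite{G}; see also \cite{HR}. Cutting off wave packets scale by scale follows \cite{GMW}. The second bound in Lemma \ref{onestep} is the refined decoupling theorem of Guth--Iosevich--Ou--Wang \cite{GIOW} and Du--Zhang, in the weighted form of \cite{CIW} and with the lower-dimensional exponent of \cite{DORZ}. We include a short proof; related formulations with weights appear in \cite{CLPY,OA}. The stopping scale in Section \ref{sec-main} is a two-ends reduction in the spirit of \cite{W}, and the removal of $R^\epsilon$ is a simple case of Tao's method \cite{T}.

\section{Weighted $L^2$ Estimate Implies Maximal Estimates}\label{sec-red}

In this section we assume Theorem \ref{weighted} and normalize $\|f\|_2=1$.

\begin{proof}[Proof of Theorem \ref{main}]
Over each lattice unit cube of $\ZR^n$ meeting $B(0,R)$, choose a lattice cube $Q\subset\ZR^n\times[0,R+1]$ on which $\sup_Q|e^{it\Delta}f|$ is largest. Let $X_\alpha$ consist of the chosen cubes with supremum in $(\alpha,2\alpha]$. It satisfies the ball condition, so \eqref{wt} gives $\alpha^2(\#X_\alpha)^{2/p}\lesssim R^{2\gamma_{n,p}+\epsilon}$. Sum over dyadic $\alpha$ with $R^{-n}\le\alpha\lesssim1$. Smaller values contribute $O(1)$.
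\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Fix $p_n<p'<p$, and first let $\widehat f$ be supported in $B(0,\frac12)$. Take $\chi\in C_c^\infty(B(0,1))$ equal to $1$ on that ball. Let $Z\subset\ZR^{n+1}$ consist of $N$ points, at most one over each lattice unit cube of $\ZR^n$. Define $S:L^2\to\ell^2(Z)$ by $Sg(x,t)=e^{it\Delta}(\chi\widehat g)^\vee(x)$. By stationary phase the entries of $SS^*$ are $O((1+|z-z'|)^{-n/2})$.

Join two points of $Z$ when their distance is at most $N^2$. The connected components have diameter at most $N^3$. By \eqref{wt} with $p=p_n$, the corresponding diagonal blocks of $SS^*$ have norm $\lesssim N^{1-2/p_n+3\epsilon}$. The remaining entries are $O(N^{-n})$, and form a matrix of norm $O(1)$. Hence $\|S\|^2\lesssim N^{1-2/p'}$. It follows that the maximal function exceeds $\alpha$ on $O(\alpha^{-p'})$ unit cubes. Since it is also bounded, its $L^p$ norm is $O(1)$.

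Put $s(p)=\frac n2-\frac np$. By scaling and the triangle inequality, the maximal operator maps $\dot B^{s(p)}_{2,1}$ to $L^p$ for every $p>p_n$. Real interpolation \cite[Chapters 5 and 6]{BL} between exponents on either side of $p$ shows that it maps $\dot B^{s(p)}_{2,2}=\dot H^{s(p)}$ to $L^{p,2}\subset L^p$.
\end{proof}

We also restrict the range of $p$ in Theorem \ref{weighted}. Write $\lambda=1-\frac2p$, $\gamma=\gamma_{n,p}$ and $\lambda_0=\frac2{(n+1)(n+2)}$. The quantity $\frac{2m}{m+1}-\lambda(n+m)$ increases by $\frac{2}{m(m+1)}-\lambda$ from $m-1$ to $m$. For $\lambda\le\lambda_0$ we therefore have $2\gamma=\frac n{n+1}-n\lambda$. Since $\#X\lesssim R^n$, these cases follow from the case $\lambda=\lambda_0$. From now on $\lambda\ge\lambda_0$, so that
\begin{equation}\label{gamma}
\frac{2m}{m+1}-\lambda(n+m)\le4\gamma\qquad\text{for } m=0,1,\dots,n+1 .
\end{equation}

\section{Polynomial Partitioning}

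We write $Z(P)$ for the zero set of $P$, and $C_D$ for constants depending on $D$ and the dimension. In the following theorem, points may be repeated.

\begin{theorem}[Guth--Katz \cite{GK}]\label{GK}
Given $N$ points in $\ZR^d$ and $D\ge1$, there is a polynomial $P\neq0$ of degree at most $D$ such that each component of $\ZR^d\setminus Z(P)$ contains at most $C_dD^{-d}N$ of the points.
\end{theorem}

Two elementary lemmas will handle the points near $Z(P)$.

\begin{lemma}\label{wall}
Let $P\ne0$ have degree at most $D$, let $R\geq2$, and let $1\le\rho\le R$. There is a set $\mathcal Y$ of at most $C_D\log R$ polynomials of degree at most $D$ with the following property. If $z\in[-R,R]^d$ and ${\rm dist}(z,Z(P))\le\rho$, then some $y\in\mathcal Y$ satisfies $|\nabla y(z)|\ge1$, and $|y|\le C_D\rho$ on $B(z,2\rho)$.
\end{lemma}

\begin{proof}
Choose $\alpha$ with $|\alpha|\ge1$ to maximize $b=\rho^{|\alpha|}|\partial^\alpha P(z)|$. Taylor's formula, evaluated at a nearby zero, gives $|P(z)|\le C_Db$. Write $\partial^\alpha=\partial_l\partial^\beta$, let $2^m\le|\partial^\alpha P(z)|<2^{m+1}$, and put $y=2^{-m}\partial^\beta P$. Then $|\partial_ly(z)|\ge1$, and $\rho^{|\beta'|}|\partial^{\beta'}y(z)|\le C_D\rho$ for all $\beta'$. This gives both bounds. Finally, $2^m$ is within a factor $R^{C_D}$ of the largest nonconstant coefficient of $P$. So there are at most $C_D\log R$ pairs $(\beta,m)$.
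\end{proof}

\begin{lemma}\label{cyl}
Let $y(x,t)$ have degree at most $D$, let $\ell:\ZR\to\ZR^n$ be affine, and let $\rho,M>0$. Put $M(t)=\sup_{|x-\ell(t)|\le\rho}|y(x,t)|$. There is a set of at most $2D$ times such that, if an interval $I$ avoids them and $M(t)\le M$ for one $t\in I$, then $M(t)\le C_DM$ for all $t\in I$.
\end{lemma}

\begin{proof}
The mean $g(t)$ of $y(x,t)^2$ over $|x-\ell(t)|\le\rho$ is a polynomial of degree at most $2D$, and $g(t)\le M(t)^2\le C_Dg(t)$. Take the roots of $g-2M^2$. If this polynomial vanishes identically, there is nothing to prove.
\end{proof}

\section{Wave Packets Decomposition}

Fix a large integer $J$ and put $\eta=1/J$. We may assume that $R=K^{2J}$, where $K$ is a large power of $2$. It suffices to prove \eqref{wt} with $K^{O(1)}$ in place of $CR^\epsilon$. Here and below, \emph{the constants in $O(1)$ and $O(\eta)$ depend only on $n$}. Constants in $\lesssim$ and $\sim$ may also depend on $J$ and $C_0$. The symbol $o(1)$ refers to $K\to\infty$ with $J$ and $C_0$ fixed, and $A\lessapprox B$ means $A\le K^{o(1)}B$.

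We also use a dilation factor $L=K^\delta$ and a degree $D$. We let $\delta\to0$ and $D\to\infty$ so slowly that constants depending on $\delta$ and $D$ are $K^{o(1)}$, and Schwartz tails beyond distance $L^{1/2}$ are smaller than any power of $R^{-1}$. Errors of this size are called negligible and are omitted.

After splitting $f$, reflecting coordinates and rescaling time, we may work with
\[
u(x,t)=(2\pi)^{-n}\int e^{i(x\cdot\xi-t|\xi|^2/2)}\widehat f(\xi)\,d\xi,\qquad {\rm supp}\,\widehat f\subset[0,1)^n,\quad\|f\|_2=1 .
\]

For $0\le i\le J$, let $\Theta_i$ be the partition of $[0,1)^n$ into cubes $\tau$ of side $K^{-i}$, called caps. Let $\xi_\tau$ be the lower corner of $\tau$, and put
\[
\cA_\tau(x,t)=\big(K^{-i}(x-t\xi_\tau),\,K^{-2i}t\big).
\]
A \emph{tube of level $i$} is a set $T=\cA_\tau^{-1}Q$, labelled by its cap $\tau(T)=\tau\in\Theta_i$, where $Q$ is a lattice unit cube. It has width $K^i$ and a time interval $I(T)$ of length $K^{2i}$. Its \emph{core line} passes through its center with direction $(\xi_\tau,1)$. Dilates $LT$ are taken about the center. Fix a Schwartz function $\varphi\geq0$ with integral $1$ and spectrum in the unit ball, and put $\psi_T=(1_Q*\varphi)\circ\cA_\tau$. For each $\tau$ these functions are positive and sum to $1$.

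A \emph{family} $\cF=(\TT_0,\dots,\TT_J)$ consists of a finite set $\TT_i$ of tubes of each level $i$. Let $u_\tau$ be the part of $u$ with frequencies in $\tau$. For $T\in\TT_i$ with cap $\tau$, define downwards from $i=J$
\[
F_T=\psi_Tu_\tau\quad(i=J),\qquad F_T=\psi_T\sum_{\sigma\in\Theta_{i+1},\,\sigma\subset\tau}F_\sigma\quad(i<J),
\]
where $F_\sigma$ is the sum of the $F_{T'}$ with $T'\in\TT_{i+1}$ and $\tau(T')=\sigma$. Put
\[
M_i=\sum_{\tau\in\Theta_i}\|F_\tau\|_{L^2(\ZR^{n+1})}^2,\qquad\|\cF\|=M_0^{1/2}.
\]
The quantity $\|\cF\|$ is subadditive under partitions of any one $\TT_i$. The function $F_T$ is negligible outside $L^{1/2}T$. Its spectrum lies in a box with sides $\lesssim K^{-i},\dots,K^{-i},K^{-2i}$, tangent to the paraboloid over $\tau$. Bernstein's inequality and the positivity of $\psi_T$ give
\begin{equation}\label{bern}
\|F_T\|_\infty^2\lesssim|T|^{-1}\|F_T\|_2^2,\qquad\sum_{T\in\TT_i}\|F_T\|_2^2\le M_i .
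\end{equation}

Start with $\TT_0=X$, and for $i\ge1$ take all tubes that meet $B(0,LR)$. For this family $F_Q$ is $\psi_Qu$ up to a negligible error, so the left side of \eqref{wt} is $\lesssim\|\cF\|^2$. For each of its subfamilies, $M_J\lessapprox R$.

Next we relate consecutive levels. Let $\tau\in\Theta_i$ with $i<J$.
\begin{itemize}
\item A \emph{disc} is a set $\cA_\tau^{-1}\big((Km+[0,K)^n)\times[l,l+1)\big)$ with $(m,l)\in\mathbb Z^{n+1}$. It consists of $K^n$ tubes with cap $\tau$. It is \emph{occupied} if one of them is in $\TT_i$.
\item The disc is \emph{adjacent} to a tube $T'$ of level $i+1$ if $\tau(T')\subset\tau$ and the disc meets $LT'$. We then write $T\prec T'$ for each tube $T$ of the disc.
\item A \emph{cluster} consists of the tubes of level $i+1$ with caps in $\tau$ and centers in $\cA_\tau^{-1}(K^2(m+[0,1)^{n+1}))$, for some $m\in\mathbb Z^{n+1}$.
\end{itemize}
At each level we keep only the clusters with $m$ in one residue class modulo $\lceil L^2\rceil$. For a suitable choice this costs a factor $K^{o(1)}$. Call the resulting family $\cF_0$. In it, each disc is adjacent to tubes of at most one cluster. All families below are subfamilies of $\cF_0$.

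\begin{definition}
A set of tubes of level $i+1$ is \emph{$k$-flat} if for each cluster there is an affine $k$-plane $V\subset\ZR^n$ such that its members $T$ in that cluster satisfy
\[
{\rm dist}(\xi_{\tau(T)},V)\le K^{-i-1+(n+1-k)\eta}.
\]
\end{definition}

Suppose that $\TT_{i+1}$ is $k$-flat, and fix the planes. Give each disc of level $i$ the plane $V$ of the adjacent cluster, or any $k$-plane if there is none. Let $V_0$ be the linear subspace parallel to $V$. The tubes of the disc have positions $m\in\mathbb Z^n$ in the coordinates $\cA_\tau$. Sort them into \emph{pieces} according to which cube of a unit grid in $V_0$ contains the orthogonal projection of $m$. A piece has $\lesssim K^{n-k}$ tubes.

We need decoupling in the following form. For $k<n$ it follows from the $k$-dimensional case by freezing the normal variables, as in \cite[Section 9]{G}.

\begin{theorem}[Bourgain--Demeter \cite{BD}]\label{BD}
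Let $1\le k\le n$ and $q=2(k+2)/k$. Let $\tau$ range over disjoint cubes of side $\sim H^{-1/2}$ in $[0,1]^n$, all within distance $\lesssim H^{-1/2}$ of an affine $k$-plane. Suppose $G_\tau$ has spectrum within distance $\lesssim H^{-1}$ of the paraboloid over a bounded dilate of $\tau$. If $Q$ is a cube of side $H$ and center $z_Q$, then for all $\epsilon,E>0$
\[
\Big\|\sum_\tau G_\tau\Big\|_{L^q(Q)}^2\le C_{\epsilon,E}H^\epsilon\sum_\tau\|G_\tau\|^2_{L^q((1+|z-z_Q|/H)^{-E}dz)} .
\]
\end{theorem}

\begin{lemma}\label{onestep}
Suppose that $\TT_{i+1}$ is $k$-flat and that each of its tubes is adjacent to at most $N$ occupied discs. Suppose that each disc contains at most $N'$ tubes of $\TT_i$, and each piece at most $N''$. Then
\[
M_i\lessapprox K^{O(\eta)}\min\Big\{\frac{N}{K^2}\cdot\frac{N''}{K^{n-k}},\ \Big(\frac{NN'}{K^{n+2}}\Big)^{\frac2{k+2}}\Big\}M_{i+1}.
\]
\end{lemma}

\begin{proof}
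By parabolic rescaling we may take $i=0$. Different clusters live on essentially disjoint sets, so we may treat one cluster. Splitting it into $K^{O(\eta)}$ groups, we may assume that its caps are within distance $\lesssim1/K$ of a translate of $V$. Let $F$ be the sum of the $F_T$ in the group. Let $Y$ be the union of the cubes $L^{1/2}Q$, where $Q\in\TT_0$ lies in a disc adjacent to the cluster. By \eqref{bern}, it suffices to bound $\int_Y|F|^2$ by the stated minimum times $\sum_T\|F_T\|_2^2$.

\emph{First bound.} For fixed $t$, the spectrum of $F(\cdot,t)$ lies in a box with sides $\lesssim1$ along $V_0$ and $\lesssim1/K$ along $V_0^\perp$. Hence $|F|^2\lesssim|F|^2*\phi$ in the $x$ variable, where $\phi$ is an even, $L^1$-normalized, rapidly decaying weight adapted to the dual plate. The $L^{1/2}$-dilate of such a plate sees only $\lessapprox1$ pieces. So $1_Y*\phi\lessapprox N''K^{k-n}$, and this function is negligible outside the $CL^{1/2}$-dilates of the occupied discs. Local $L^2$ orthogonality on $K$-cubes in $x$ now gives
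\[
\int_Y|F|^2\lessapprox\frac{N''}{K^{n-k}}\sum_T\int_{Y'}|F_T|^2,
\]
where $Y'$ is the union of the $C'L^{1/2}$-dilates of the occupied discs. Finally $|Y'\cap L^{1/2}T|\lessapprox NK^n$, and we apply \eqref{bern} with $|T|=K^{n+2}$.

\emph{Second bound.} We have $|Y\cap\frac12LT|\lessapprox NN'$. If $k=0$ there are boundedly many caps, and the bound follows from \eqref{bern}. Let $k\ge1$ and $q=2(k+2)/k$. By pigeonholing we may assume that there are $n_0$ tubes, all with $\|F_T\|_2\sim a$. With $z_T$ the center of $T$, put
\[
w_T(z)=\big(1+L^{-1/2}|\cA_{\tau(T)}(z-z_T)|\big)^{-\delta^{-3}} .
\]
This weight is $\gtrapprox1$ on $L^{1/2}T$ and negligible outside $\frac12LT$. For a dyadic cube $\tau$, let $G_\tau$ and $W_\tau$ be the sums of $F_T$ and of $w_T$ over the tubes with $\tau(T)\subset\tau$. Put $\mathcal I(\tau)=\int|G_\tau|^qW_\tau^{1-q/2}$, omitting cubes $\tau$ with no tubes.

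Suppose $\tau$ has side $H/K$, and rescale it to the unit cube. Then $w_T(z)\le C_\delta(1+|z-z'|/H)^{\delta^{-3}}w_T(z')$. Apply Theorem \ref{BD} on each $H$-cube $Q$, with subcubes $\tau'$ of side $\sim H^{-1/2}$. Follow it by H\"older's inequality in the form
\[
\Big(\sum_{\tau'}b_{\tau'}^2\Big)^{q/2}W_\tau(z_Q)^{1-q/2}\le\sum_{\tau'}b_{\tau'}^q\,W_{\tau'}(z_Q)^{1-q/2}.
\]
Taking $E$ large in terms of $\delta$ and summing over $Q$, we obtain $\mathcal I(\tau)\le C_{\epsilon,\delta}K^\epsilon\sum_{\tau'}\mathcal I(\tau')$. After $\lesssim\log(1/\delta)$ such steps we reach $H\le L$. At that point $W_\tau\lessapprox1$ and $|G_\tau|\le W_\tau\max_T|F_T|/w_T$, so
\[
\mathcal I(\tau)\lessapprox\sum_{\tau(T)\subset\tau}\int|F_T|^qw_T^{-q}\lessapprox\sum_{\tau(T)\subset\tau}\|F_T\|_q^q .
\]
Choosing $\epsilon$ small in terms of $\delta$ and using \eqref{bern}, we get $\mathcal I([0,1)^n)\lessapprox n_0a^q|T|^{1-q/2}$. By H\"older's inequality,
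\[
\int_Y|F|^2\le\mathcal I([0,1)^n)^{2/q}\Big(\sum_T\int_Yw_T\Big)^{1-2/q}\lessapprox n_0a^2\Big(\frac{NN'}{|T|}\Big)^{1-2/q}.
\]
Since $1-\frac2q=\frac2{k+2}$, this is the second bound.
\end{proof}

\section{Properties of an Extremal Family}

A \emph{chain} of $\cF$ is a sequence $\omega=(T_0,\dots,T_J)$ with $T_i\in\TT_i$ and $T_i\prec T_{i+1}$. We write $z=(x,t)$ for the center of $T_0$, and $\xi=\xi_{\tau(T_J)}$. By induction, $z\in2LT_i$ for all $i$. Thus $z$ and $T_s$ determine $T_0,\dots,T_{s-1}$ up to $K^{o(1)}$ choices. In particular, the number $\Gamma(\cF)$ of chains is at most $R^{O(1)}$. If $\cF$ has no chain, then expanding the definition shows that $\|\cF\|$ is negligible.

If $\|\cF_0\|\le K^{O(1)}$ we are done, so we assume that $\|\cF_0\|$ exceeds a sufficiently large power of $K$.

\begin{lemma}\label{uniform}
There are a family $\cF$, integers $0\le k_i\le n$, and numbers $N_i,N_i',N_i''\geq1$, for $0\le i<J$, with the following properties.

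(i) $\|\cF_0\|\le K^{O(1)}\|\cF\|$, and $\TT_{i+1}$ is $k_i$-flat.

(ii) Each tube of $\TT_{i+1}$ is adjacent to $\sim N_i$ occupied discs. Each occupied disc contains $\sim N_i'$ tubes of $\TT_i$, and each piece contains either none or $\sim N_i''$.

(iii) Let $\PP$ be the uniform probability on the chains of $\cF$. If $k_i\ge1$ and $\TT'\subset\TT_{i+1}$ is $(k_i-1)$-flat, then $\PP(T_{i+1}\in\TT')\lessapprox K^{-\eta/2}$.
\end{lemma}

\begin{proof}
Let $k_i(\cF)$ be the least $k$ for which $\TT_{i+1}$ is $k$-flat. Among families with a chain, choose $\cF^*$ to maximize
\[
\|\cF\|\,\Gamma(\cF)^{-\eta}K^{-\eta\sum_ik_i(\cF)} .
\]
Put $k_i=k_i(\cF^*)$ and fix the corresponding planes. Since $R^{O(\eta)}K^{\eta nJ}=K^{O(1)}$, we have $\|\cF_0\|\le K^{O(1)}\|\cF^*\|$. Maximality has two consequences for a subfamily $\cF'$ of $\cF^*$:
\begin{itemize}
\item if $k_i(\cF')<k_i$ for some $i$, then $\|\cF'\|\le K^{-\eta}\|\cF^*\|$;
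\item if $\|\cF'\|\gtrapprox\|\cF^*\|$, then $\Gamma(\cF')\gtrapprox\Gamma(\cF^*)$.
\end{itemize}

At each level $i+1$, repeatedly remove a $(k_i-1)$-flat set of tubes that is used by at least $K^{-\eta/2}\Gamma(\cF^*)$ chains of $\cF^*$, as long as such a set remains. There are at most $K^{\eta/2}$ removals per level. By the first consequence, together they reduce the norm by at most $JK^{-\eta/2}\|\cF^*\|$.

Now pigeonhole dyadically, for $i=0,1,\dots,J$ in this order. If $i\ge1$, first sort the tubes of $\TT_i$ by their number of adjacent occupied discs. The class with no such disc has no chain, and is negligible. If $i<J$, next sort the pieces by their number of remaining tubes, and then sort the discs in the same way. Each time keep the class with the largest norm. Later choices preserve the earlier uniformities. The result $\cF$ satisfies (i), (ii) and $\|\cF\|\gtrapprox\|\cF^*\|$. The second consequence then gives (iii).
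\end{proof}

Fix this family. By (ii), every tube of $\TT_i$ is the top of $\sim\prod_{j<i}N_jN_j'$ partial chains. Therefore
\begin{equation}\label{markov}
\PP(T_i=T\mid T_{i+1},\dots,T_J)\sim(N_iN_i')^{-1}\qquad\text{for each } T\in\TT_i \text{ with } T\prec T_{i+1}.
\end{equation}
Define exponents by
\[
\#X=K^h,\qquad N_i=K^{2-e_i},\qquad N_iN_i'=K^{n+2-d_i},\qquad N_i''=K^{n-k_i-\nu_i}.
\]
Then $0\le e_i\le2$, $0\le d_i\le n+2$ and $\nu_i\ge0$, up to errors $o(1)$. Since $J$ is fixed, we ignore such errors in exponents. Put $\bar k_i=\max_{j\le i}k_j$. Applying Lemma \ref{onestep} at each level, and using $J\eta=1$, we obtain
\begin{equation}\label{analytic}
\log_K\|\cF_0\|^2\le\sum_{i<J}(2-E_i)+O(1),\qquad E_i=\max\Big\{e_i+\nu_i,\ \frac{2d_i}{\bar k_i+2}\Big\}.
\end{equation}

\section{Main Proposition}\label{sec-main}

The next proposition contains all the geometry. Sums over $j$ involving $e_{s,j}$ are taken over $s/2<j<s$.

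\begin{proposition}\label{prop}
There are integers $0\le\kappa_0\le\dots\le\kappa_{J-1}\le n$ and numbers $0\le e_{s,j}\le e_j$ with the following properties. Put
\[
g_i=(\kappa_i+1)(2-e_i)+(n-\kappa_i-\nu_i)_+,\qquad\beta_s=\sum_{i<s}d_i-s-\sum_je_{s,j}.
\]

(a) $\bar k_i\le\kappa_i$ for all but $O(1)$ indices $i$.

(b) $\beta_s\ge-O(1)$ for $0\le s\le J$.

(c) For $0\le s\le J$,
\[
h\ge\sum_{s\le i<J}g_i+\sum_j(\bar k_{2j-s}+1)(2-e_{s,j})+ns-\beta_s-O(1).
\]
\end{proposition}

We first deduce Theorem \ref{weighted}. We use summation by parts in the following form: if the initial partial sums of a sequence $(a_i)$ are all at least $-C$, where $C\geq0$, and $w_i\in[0,1]$ is nonincreasing, then $\sum w_ia_i\ge-C$.

\begin{proof}[Proof of Theorem \ref{weighted}]
By \eqref{analytic}, it suffices to show that
\begin{equation}\label{goal}
\sum_{i<J}(2-E_i)\le\lambda h+4\gamma J+O(1).
\end{equation}
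Put
\[
\phi_i=n+2+\kappa_i-g_i=(\kappa_i+1)e_i+\min(\nu_i,n-\kappa_i)\geq 0,
\]
and choose $\sigma\in\{0,\dots,J\}$ to minimize $\sum_{i<\sigma}(\phi_i-2)$. Then
\begin{equation}\label{twoends}
\sum_{\sigma\le i<m}(\phi_i-2)\ge0\quad(m\ge\sigma),\qquad\sum_{m\le i<\sigma}\phi_i\le2(\sigma-m)\quad(m\le\sigma).
\end{equation}

\emph{Levels $i\ge\sigma$.} Let $w_i=(\frac1{\kappa_i+1}-\lambda)_+$, a nonincreasing sequence. We claim that
\[
2-E_i-\lambda g_i\le4\gamma-w_i(\phi_i-2).
\]
If $w_i=0$, then $2-E_i\le2-e_i\le\lambda g_i$. Otherwise we use $E_i\ge\phi_i/(\kappa_i+1)$ to bound the left side by
\[
\frac{2\kappa_i}{\kappa_i+1}-\lambda(n+\kappa_i)-w_i(\phi_i-2),
\]
and apply \eqref{gamma}. Summation by parts and \eqref{twoends} now give
\begin{equation}\label{top}
\sum_{i\ge\sigma}(2-E_i)\le\lambda\sum_{i\ge\sigma}g_i+4\gamma(J-\sigma).
\end{equation}

\emph{Levels $i<\sigma$.} Define $h_0$ and $\zeta$ by
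\[
h_0=h-\sum_{i\ge\sigma}g_i=\sum_{i<\sigma}(n+\bar k_i)+\zeta .
\]
Fix $s\le\sigma$. For $0\le i<s$, put $a_i=(\bar k_i+1)e_{s,j}$ if $i=2j-s$ with $s/2<j<s$, and $a_i=0$ otherwise. Since $\bar k$ is monotone and bounded, $\sum_j2(\bar k_{2j-s}+1)=\sum_{i<s}(\bar k_i+1)+O(1)$. Parts (a) and (c) therefore give
\[
\beta_s+\sum_{i<s}a_i+\sum_{s\le i<\sigma}\phi_i\ge2\sigma-s-\zeta-O(1).
\]
By (a), $a_{2j-s}\le(\bar k_j+1)e_j\le\phi_j$ for all but $O(1)$ indices $j$. So for $0\le m\le s$, \eqref{twoends} gives
\[
\sum_{m\le i<s}a_i+\sum_{s\le i<\sigma}\phi_i\le\sum_{\frac{s+m}2\le j<\sigma}\phi_j+O(1)\le2\sigma-s-m+O(1).
\]
Subtracting, and taking (b) into account, we find
\begin{equation}\label{partial}
\beta_s+\sum_{i<m}a_i\ge(m-\zeta)_+-O(1)\qquad(0\le m\le s).
\end{equation}
The case $s=0$ shows that $\zeta\ge-O(1)$.

Sum \eqref{partial} by parts, with weight $1$ on $\beta_s$ and weight $1/(\bar k_i+1)$ on $a_i$. The result is
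\[
\sum_{i<s}d_i=s+\beta_s+\sum_je_{s,j}\ge\sum_{i<s}\Big(1+\frac{1_{i\ge\zeta}}{\bar k_i+1}\Big)-O(1)\qquad(s\le\sigma).
\]
Put $m_i=\bar k_i+1$ if $i<\zeta$, and $m_i=\bar k_i$ otherwise. A further summation by parts, with weights $2/(\bar k_i+2)$, gives
\[
\sum_{i<\sigma}E_i\ge\sum_{i<\sigma}\frac{2}{\bar k_i+2}\Big(1+\frac{1_{i\ge\zeta}}{\bar k_i+1}\Big)-O(1)=\sum_{i<\sigma}\frac2{m_i+1}-O(1).
\]
On the other hand, $\sum_{i<\sigma}(n+m_i)\le h_0+O(1)$. By \eqref{gamma},
\[
\sum_{i<\sigma}(2-E_i)\le\sum_{i<\sigma}\frac{2m_i}{m_i+1}+O(1)\le\lambda h_0+4\gamma\sigma+O(1).
\]
Adding \eqref{top} proves \eqref{goal}.
\end{proof}

\section{Proof of Proposition \ref{prop} Part (b)}

Call an event \emph{large} if its probability is $\gtrapprox1$. For $j\le w$, define the \emph{segment} of a chain by
\[
S_{w,j}=\big(T_w,\,I(T_{w-1}),\dots,I(T_j)\big).
\]
It records a part of $T_w$ of length about $K^{2j}$ near $z$. For $j<w$, consider the conditional probability, given $S_{w,j+1}$, of the value that $S_{w,j}$ takes. By pigeonholing, there are a large event $\Omega_0$ and numbers $e_{w,j}$ such that
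\begin{equation}\label{seg}
\PP(S_{w,j}\mid S_{w,j+1})\sim K^{e_{w,j}-2}\qquad\text{on }\Omega_0,\text{ for all } j<w .
\end{equation}
The tubes $T_{j+1},\dots,T_J$ determine $S_{w,j+1}$, and only $\lessapprox1$ discs adjacent to $T_{j+1}$ have a given time interval. By \eqref{markov}, the left side of \eqref{seg} is $\lessapprox1/N_j$. Hence $e_{w,j}\le e_j$. Also $e_{w,j}\ge0$, because $\Omega_0$ is large and $S_{w,j+1}$ has $\lessapprox K^2$ continuations.

Part (b) is trivial for $s=0$. Let $s\ge1$ and $j_s=\lfloor s/2\rfloor+1$. Let $S$ be a value of $S_{s,j_s}$ that occurs on $\Omega_0$, with tube $T$. By \eqref{markov} and \eqref{seg}, for every point $z'$,
\begin{align*}
\PP(z=z',\,T_s=T)&\lessapprox\PP(T_s=T)\prod_{i<s}K^{d_i-n-2},\\
\PP(S_{s,j_s}=S)&\sim\PP(T_s=T)\prod_{s/2<j<s}K^{e_{s,j}-2}.
\end{align*}
Dividing, we get
\begin{equation}\label{spread}
\PP(z=z'\mid S_{s,j_s}=S)\le K^{-ns+\beta_s+O(1)}.
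\end{equation}
The segment $S$ confines $z$ to a ball of radius $K^{s+3}$. This ball meets at most $K^{ns+O(1)}$ cubes of $X$. Summing \eqref{spread} over $z'$ proves (b).

\section{Proof of Proposition \ref{prop} Parts (a) and (c)}

We identify the cubes of $X$ with their centers. We shall cut $X$ into smaller and smaller cells while keeping a large set of chains. For $j\le w$, put
\[
\Pi_{w,j}(\omega)=\big\{(x',t'):|t'-t|\le L^2K^{2j},\ |x'-x-(t'-t)\xi|\le L^2K^w\big\}.
\]
Recall that $z\in2LT_i$ for all $i$, and that $|\xi-\xi_{\tau(T_w)}|\lesssim K^{-w}$. It follows that $\Pi_{w,j}(\omega)$ lies within horizontal distance $L^3K^w$ of the core line of $T_w$. It also follows that $\Pi_{w,j}(\omega)$ contains the point $z'$ of every chain $\omega'$ with the same $S_{w,j}$.

\begin{definition}
A \emph{state} at $(w,j)$, of \emph{dimension} $\kappa$ and \emph{size} $H$, consists of a large event $\Omega\subset\Omega_0$ and disjoint subsets of $X$, called cells. The cells cover the points $z$ of the chains in $\Omega$, and each has at most $K^H$ elements. Each cell carries an ordering of the spatial coordinates and polynomials $y_1,\dots,y_{n-\kappa}$ of degree at most $D$, with $y_l$ independent of $x_1,\dots,x_{l-1}$. We require the following for all $\omega,\omega'\in\Omega$.

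(S1) If $z'\in\Pi_{w,j}(\omega)$, then $z$ and $z'$ lie in the same cell.

(S2) For each $l$ there are $w_l\ge w$ and $j\le j_l\le w_l$, common to all cells, with \emph{precision} $a_l=2j_l-w_l\ge1$. The polynomial $y_l$ of the cell of $z$ satisfies $|\partial_{x_l}y_l(z)|\gtrapprox1$, and on $\Pi_{w_l,j_l}(\omega)$
\begin{equation}\label{deriv}
|\nabla_xy_l|\lessapprox1,\qquad|\nabla^2_xy_l|\lessapprox K^{-w_l},\qquad|\partial_ty_l+\xi\cdot\nabla_xy_l|\lessapprox K^{-a_l}.
\end{equation}
If $z'\in\Pi_{w_l,j_l}(\omega)$, then the cells of $z$ and $z'$ carry the same $y_l$.
\end{definition}

A state remains a state if we lower $w$ or $j$, or pass to a large subevent. When a cell is subdivided, its parts inherit its polynomials. Note that $w_l\ge j_l\ge a_l$. Write $y=(y_1,\dots,y_{n-\kappa})$. By the triangular structure, the $n-\kappa$ singular values of $\nabla_xy(z)$ are $\gtrapprox1$.

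\begin{lemma}\label{tangent}
Suppose that all precisions of a state are at least $i+2$, where $0\le i<J$. Then $k_i\le\kappa$. Moreover, after passing to a large subevent, the restriction of $\nabla_xy(z)$ to $V_0^\perp$ has $n-\kappa$ singular values $\gtrapprox1$. Here $V$ is the plane of the cluster of $T_{i+1}$.
\end{lemma}

\begin{proof}
Call $\omega\in\Omega$ bad if $|v\cdot\nabla_xy_l(z)|>K^{-\eta/2}$ for some $l$ and some unit vector $v\in V_0$. If $k_i=0$ there are no bad chains. Otherwise, we claim that the tubes $T_{i+1}$ of the bad chains form a $(k_i-1)$-flat set.

Fix a bad chain $\omega_0$, with its point $z_0$ and its $l$ and $v$. Let $\omega\in\Omega$ have its tube $T_{i+1}$ in the same cluster. Since $w_l,j_l\ge i+2$, we have $z_0\in\Pi_{w_l,j_l}(\omega)$. By (S2), the two chains have the same $y_l$, and
\[
|\partial_ty_l(z_0)+\xi\cdot\nabla_xy_l(z_0)|\lessapprox K^{-i-2}.
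\]
The expression on the left is an affine function of $\xi$. Its gradient is $\lessapprox1$, and its slope along $v$ exceeds $K^{-\eta/2}$ in absolute value. Its zero set in $V$ is thus a $(k_i-1)$-plane. Since $\TT_{i+1}$ is $k_i$-flat, the distance from $\xi_{\tau(T_{i+1})}$ to this plane is $\lessapprox K^{-i-1+(n+1-k_i)\eta+\eta/2}$. This proves the claim.

By Lemma \ref{uniform}(iii), the bad chains have probability $\lessapprox K^{-\eta/2}$, and we discard them. For the remaining chains, composing $\nabla_xy(z)$ with the projection onto $V_0^\perp$ changes it by $\lesssim K^{-\eta/2}$. This gives the singular value bound, and hence $n-\kappa\le n-k_i$.
\end{proof}

The next two lemmas reduce the length and the width of a state.

\begin{lemma}\label{shorten}
Let $w/2<j<w$. From a state at $(w,j+1)$ of dimension $\kappa$ and size $H$, we can obtain a state at $(w,j)$ of one of two kinds:

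(cellular) it has dimension $\kappa$ and size $H-(\kappa+1)(2-e_{w,j})+O(\eta)$;

(algebraic) it has dimension $\kappa-1\ge0$ and size $H$, and the one new polynomial has precision $2j-w$.
\end{lemma}

\begin{lemma}\label{thin}
Suppose that a state at $(i+1,i)$ has dimension $\kappa$ and size $H$, and that all its precisions are at least $i+2$. Then we can obtain a state at $(i,i)$ of dimension $\kappa$ and size $H-(n-\kappa-\nu_i)_++O(\eta)$.
\end{lemma}

\subsection{Cellular case}
We begin the proof of Lemma \ref{shorten}. In this proof a segment means a value of $S_{w,j+1}$. Put $\rho=L^3K^w$. Let $m^*$ be the largest integer with $D^{m^*}\le K^{2-e_{w,j}-\eta}$, or $0$ if that integer is negative.

We proceed in stages $m=0,1,\dots,m^*$. At stage $m$ we have a surviving event of probability at least $2^{-m}\PP(\Omega)$. The cells have at most $(CD^{-\kappa-1})^mK^H$ elements, where $C=C(n)$. Each segment has fewer than $(D+1)^m$ \emph{cut times}, and none of them is the time of a surviving chain with that segment. We maintain the following property.

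\smallskip
\noindent$(*)$ If $\omega,\omega'$ survive, $z'\in\Pi_{w,j+1}(\omega)$, and no cut time of the segment of $\omega$ lies between $t$ and $t'$, then $z$ and $z'$ are in the same cell.
\smallskip

At stage $0$ there are no cut times, and $(*)$ is (S1). In general, the cut times of a segment divide the time axis into intervals. By $(*)$, the surviving chains with a given segment and with time in a given interval belong to one cell. We call it the cell of that interval.

Let $m<m^*$. Project each cell to the $\kappa+1$ variables $(x_{n-\kappa+1},\dots,x_n,t)$, and apply Theorem \ref{GK} to obtain a polynomial $P$ for that cell. Say that a surviving chain is in the \emph{wall} if the projection of $z$ is within $\rho$ of $Z(P)$. If the wall has more than half of the surviving probability, we stop and go to the algebraic case.

Otherwise we discard the wall and subdivide each cell by the components of the complement of $Z(P)$. In each interval that still contains a surviving chain, we add as cut times the zeros, along the core line, of the polynomial $P$ of its cell. There are at most $D$ of them. Indeed, if $P$ vanished on the whole line, all these chains would be in the wall.

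To check $(*)$, take $\omega,\omega'$ as in its statement. They were in the same cell at the previous stage. Move horizontally from $z$ to the core line, along that line to time $t'$, and horizontally to $z'$. The horizontal moves have length at most $\rho$. So the projection of this path avoids $Z(P)$, and $(*)$ follows.

Suppose that we reach stage $m^*$. Since $D\to\infty$, any fixed constant raised to the power $m^*$ is $K^{o(1)}$. Thus the surviving event is large, the cells have the size claimed, and each segment has $\lessapprox K^{2-e_{w,j}-\eta}$ cut times.

Now \emph{trim}: discard each chain whose time is within $L^2K^{2j}$ of a cut time of its segment. A cut time affects $\lessapprox1$ continuations $S_{w,j}$ of the segment. By \eqref{seg}, the discarded chains have probability $\lessapprox K^{-\eta}$. For the remaining chains, $(*)$ gives (S1) at $(w,j)$.

\subsection{Algebraic case}
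Suppose that we stop at a stage $m<m^*$. Keep the current cells and the chains in the wall. In each cell apply Lemma \ref{wall}, and choose the polynomial $y_*\in\mathcal Y$ that serves the largest probability. Keep only the chains that it serves. These still form a large event.

We regard $y_*$ as a polynomial on $\ZR^{n+1}$, independent of $x_1,\dots,x_{n-\kappa}$. For each surviving chain we have $|\nabla y_*(z)|\ge1$. We also have $|y_*|\le C_D\rho$ at time $t$, within horizontal distance $\rho$ of the core line.

In each interval, add the at most $2D$ cut times that Lemma \ref{cyl} provides for the polynomial $y_*$ of its cell. Each segment still has $\lessapprox K^{2-e_{w,j}-\eta}$ cut times, so we may trim as before. This gives (S1) at $(w,j)$, and also $|y_*|\lessapprox K^w$ on $\Pi_{w,j}(\omega)$.

Map $\Pi_{w,j}(\omega)$ affinely to a unit cylinder and use the equivalence of norms on polynomials of degree at most $D$. We obtain \eqref{deriv} for $y_*$, with $(w_l,j_l)=(w,j)$.

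Since $2j-w\ge1$, the derivative of $y_*$ along $(\xi,1)$ is $\lessapprox K^{-1}$. As $|\nabla y_*(z)|\ge1$, some spatial partial derivative is $\gtrsim1$ at $z$. In particular $\kappa\ge1$. In each cell keep the most likely such coordinate, rename it $x_{n-\kappa+1}$, and set $y_{n-\kappa+1}=y_*$. The last requirement in (S2) follows from (S1). This proves Lemma \ref{shorten}.

\subsection{Transverse slicing}
We prove Lemma \ref{thin}, assuming as we may that $n-\kappa-\nu_i>0$. First pass to the subevent given by Lemma \ref{tangent}.

By \eqref{deriv}, each $y_l$ varies by less than some $\rho'=K^{i+o(1)}$ on $\Pi_{i,i}(\omega)$. Divide each cell into \emph{slices} according to the vector $\lfloor y(z)/\rho'\rfloor\in\mathbb Z^{n-\kappa}$, and keep the most likely class of this vector modulo $2$. If $z'\in\Pi_{i,i}(\omega)$, then $z$ and $z'$ are in the same cell, and their vectors differ by at most $1$ in each entry. For surviving chains the vectors are therefore equal. So (S1) holds at $(i,i)$, with the slices as cells.

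It remains to show that most chains lie in small slices. Condition on $T_{i+1},\dots,T_J$ and on the piece containing $T_i$. The surviving chains with these data have the same $S_{i+1,i}$, so they lie in one cell. Fix one of them, with point $z_0$ and with $T_i$ at position $m_0\in\mathbb Z^n$. For another, with point $z$ and position $m$,
\[
z=z_0+(t-t_0)(\xi,1)+(v,0),\qquad|t-t_0|\lessapprox K^{2i},\qquad|v-K^i(m-m_0)|\lessapprox K^i .
\]
Since $|m-m_0|\lesssim K$ and $w_l\ge a_l\ge i+2$, \eqref{deriv} gives
\[
\big|y(z)-y(z_0)-K^i\nabla_xy(z_0)(m-m_0)\big|\lessapprox K^i .
\]
Within a piece, the projection of $m-m_0$ onto $V_0$ is bounded. By Lemma \ref{tangent}, a given slice therefore arises from $\lessapprox K^{(n-k_i)-(n-\kappa)}$ positions $m$. By \eqref{markov}, the conditional probability of surviving and lying in that slice is
\[
\lessapprox K^{\kappa-k_i}/N_i''=K^{-(n-\kappa-\nu_i)} .
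\]
The cell has at most $K^{n-\kappa-\nu_i-\eta}$ slices with more than $K^{H-(n-\kappa-\nu_i)+\eta}$ elements. Discarding these slices in every cell removes probability $\lessapprox K^{-\eta}$. This proves Lemma \ref{thin}.

\subsection{Conclusion}
Start at $(J,J)$ with the event $\Omega_0$, the single cell $X$, dimension $n$ and size $h$. For $i=J-1,\dots,0$, round $i$ consists of the moves
\[
(i+1,i+1)\ \longrightarrow\ (i+1,i)\ \longrightarrow\ (i,i),
\]
made by Lemma \ref{shorten} and Lemma \ref{thin}. When the hypothesis of a lemma fails, we simply lower the index. Let $\kappa_i$ be the dimension after round $i$. It is nondecreasing in $i$.

Call round $i$ exceptional if $i\le1$, or if the algebraic case occurs in round $i$, $i+1$ or $i+2$. There are $O(1)$ exceptional rounds. A polynomial created in round $i'$ has precision $i'-1$. So in a nonexceptional round $i$, all precisions are at least $i+2$. Lemma \ref{tangent}, applied at every level up to $i$, then gives $\bar k_i\le\kappa_i$. This proves (a).

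In a nonexceptional round the size decreases by at least $g_i-O(\eta)$, since $e_{i+1,i}\le e_i$. Also $g_i=O(1)$ for every $i$. Hence the state at $(s,s)$ has size
\[
h-\sum_{s\le i<J}g_i+O(1).
\]
Some cell is nonempty, and this gives (c) for $s=0$.

For $s\ge1$, return to the state at $(s,s)$. Keep the width fixed and apply Lemma \ref{shorten} for $j=s-1,\dots,\lfloor s/2\rfloor+1$. After step $j$, all precisions are at least $2j-s$. By Lemma \ref{tangent}, the dimension is then at least $\bar k_{2j-s-2}$, provided $2j-s\ge2$. This equals $\bar k_{2j-s}$ for all but $O(1)$ values of $j$, and at most $n$ steps are algebraic. So the final state has size at most
\[
h-\sum_{s\le i<J}g_i-\sum_j(\bar k_{2j-s}+1)(2-e_{s,j})+O(1).
\]
Its event is large, so it has conditional probability $\gtrapprox1$ given some value $S$ of $S_{s,\lfloor s/2\rfloor+1}$. By (S1), the surviving chains with this segment lie in one cell. By \eqref{spread}, they have at least $K^{ns-\beta_s-O(1)}$ distinct points $z$. Comparing this with the size of the state gives (c), and completes the proof of Proposition \ref{prop}. \qed

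\begin{thebibliography}{99}

\bibitem{BL} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation Spaces}, Springer, 1976.

\bibitem{B} J. Bourgain, \emph{A note on the Schr\"odinger maximal function}, J. Anal. Math. 130 (2016), 393--396.

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015), 351--389.

\bibitem{CMW} Z. Cao, C. Miao and M. Wang, \emph{$L^p$-estimate of Schr\"odinger maximal function in higher dimensions}, arXiv:2105.03378.

\bibitem{CIW} A. Carbery, M. Iliopoulou and H. Wang, \emph{Some sharp inequalities of Mizohata--Takeuchi-type}, arXiv:2302.11877.

\bibitem{CLPY} A. Carbery, Z. K. Li, Y. Pang and P.-L. Yung, \emph{A weighted formulation of refined decoupling and inequalities of Mizohata--Takeuchi-type for the moment curve}, arXiv:2510.04345.

\bibitem{C} L. Carleson, \emph{Some analytic problems related to statistical mechanics}, Lecture Notes in Math. 779 (1980), 5--45.

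\bibitem{DK} B. Dahlberg and C. Kenig, \emph{A note on the almost everywhere behavior of solutions to the Schr\"odinger equation}, Lecture Notes in Math. 908 (1982), 205--209.

\bibitem{DGL} X. Du, L. Guth and X. Li, \emph{A sharp Schr\"odinger maximal estimate in $\mathbb R^2$}, Ann. of Math. 186 (2017), 607--640.

\bibitem{DKWZ} X. Du, J. Kim, H. Wang and R. Zhang, \emph{Lower bounds for estimates of the Schr\"odinger maximal function}, Math. Res. Lett. 27 (2020); arXiv:1902.01430.

\bibitem{DJL} X. Du and J. Li, \emph{$L^p$ estimates of the maximal Schr\"odinger operator in $\mathbb R^n$}, arXiv:2404.10958.

\bibitem{DL} X. Du and X. Li, \emph{$L^p$-estimates of maximal function related to Schr\"odinger equation in $\mathbb R^2$}, arXiv:1508.05437.

\bibitem{DORZ} X. Du, Y. Ou, K. Ren and R. Zhang, \emph{Weighted refined decoupling estimates and application to Falconer distance set problem}, arXiv:2309.04501.

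\bibitem{DZ} X. Du and R. Zhang, \emph{Sharp $L^2$ estimates of the Schr\"odinger maximal function in higher dimensions}, Ann. of Math. 189 (2019), 837--861.

\bibitem{G} L. Guth, \emph{Restriction estimates using polynomial partitioning II}, Acta Math. 221 (2018), 81--142.

\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020), 779--830.

\bibitem{GK} L. Guth and N. Katz, \emph{On the Erd\H{o}s distinct distances problem in the plane}, Ann. of Math. 181 (2015), 155--190.

\bibitem{GMW} L. Guth, D. Maldague and H. Wang, \emph{Improved decoupling for the parabola}, J. Eur. Math. Soc. 26 (2024).

\bibitem{HR} J. Hickman and K. Rogers, \emph{Improved Fourier restriction estimates in higher dimensions}, Camb. J. Math. 7 (2019).

\bibitem{KPV} C. Kenig, G. Ponce and L. Vega, \emph{Oscillatory integrals and regularity of dispersive equations}, Indiana Univ. Math. J. 40 (1991), 33--69.

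\bibitem{OA} OpenAI, \emph{Endpoint convergence for the planar Schr\"odinger equation}, and \emph{Endpoint pointwise convergence for the Schr\"odinger equation in higher dimensions}, preprints, September 2026, github.com/openai/math.

\bibitem{T} T. Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture}, Duke Math. J. 96 (1999), 363--375.

\bibitem{W} T. Wolff, \emph{An improved bound for Kakeya type maximal functions}, Rev. Mat. Iberoam. 11 (1995), 651--674.

\bibitem{Wu} S. Wu, \emph{A note on the refined Strichartz estimates and maximal extension operator}, J. Fourier Anal. Appl. 27 (2021).

\end{thebibliography}

\end{document}
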